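\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Kbar}{{\bar K}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\PGL}{\operatorname{PGL}}
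\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ram}{\operatorname{Ram}}
\newcommand{\divisor}{\operatorname{div}}
\newcommand{\Step}[2]{\par\medskip\noindent\textbf{Step #1: #2.}\enspace}

\begin{document}

\title[A Shafarevich theorem for polarized dynamical systems]
{A Shafarevich theorem for polarized dynamical systems with level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field and let $S$ be a finite set of places. We consider smooth projective varieties $V/K$ with an ample line bundle $H$ and a self-map $f$ satisfying $f^*H\equiv dH$, where $d\ge2$, the dimension $N$, and the degree $H^N$ are fixed. We prove that there is an integer $n$, independent of $K$ and $S$, such that only finitely many of these systems have good reduction outside $S$ and possess a rational point over which $f^n$ is \'etale outside $S$. For the doubling map on abelian varieties this is Faltings's theorem, which is one ingredient of the proof. We also prove finiteness for arbitrary preperiodic portraits in general position, provided that the marked points remain distinct and the unramified ones remain unramified. Both results appear to be new already for endomorphisms of $\PP^2$.
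\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $K$ is a number field, $S$ is a finite set of places of $K$ containing the archimedean ones, and $R_S$ is the ring of $S$-integers. Our model is the solution of Shafarevich's conjecture.

\begin{theorem}[Faltings \cite{Fa}; see also \cite{Za}]
\label{thm:faltings}
Abelian varieties over $K$ of a given dimension with good reduction outside $S$ fall into finitely many $K$-isomorphism classes.
\end{theorem}

The literal analogue for dynamical systems is false, as monic polynomials show. Silverman \cite{Si} recovered finiteness on $\PP^1$ by adding a level structure, namely a set of marked points that stay distinct modulo primes, and he asked what happens in higher dimension. The question is repeated in \cite[\S12]{Survey}.

An abelian variety comes with such a level structure for free. The iterated preimages of the origin under the doubling map stay distinct modulo every odd prime of good reduction. We show that this property forces finiteness for polarized dynamical systems on all smooth projective varieties, with both the variety and the map allowed to vary.

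\begin{definition}
Fix integers $N\ge1$, $d\ge2$ and $\delta\ge1$. A (\emph{polarized dynamical}) \emph{system of type $(N,d,\delta)$} over a field of characteristic $0$ is a triple $(V,H,f)$ such that:
\begin{itemize}
\item $V$ is a smooth, projective, geometrically connected variety of dimension $N$.
\item $H$ is an ample line bundle with $H^N\le\delta$.
\item $f:V\to V$ is a morphism with $f^*H\equiv dH$.
\end{itemize}
Here $\equiv$ is numerical equivalence. An \emph{isomorphism} of systems is an isomorphism of varieties that commutes with the maps and preserves the numerical classes of the line bundles. The \emph{degree} of a $k$-cycle $Z$ is $Z\cdot H^k$.
\end{definition}

\begin{definition}
A system over $K$ has \emph{good reduction outside $S$} if, for every prime $\mathfrak p\notin S$, the variety $V$ has a smooth projective model over the local ring at $\mathfrak p$ on which $H$ extends to an ample line bundle and $f$ extends to an endomorphism. Such a \emph{good model} is unique by Proposition~\ref{prop:twists}(a). A finite $\Gal(\Kbar/K)$-invariant set $X\subset V(\Kbar)$ has \emph{good reduction outside $S$} if its points have distinct reductions at every prime of $\Kbar$ not above $S$.
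\end{definition}

In our first theorem the level structure comes from one point, which need not be preperiodic.

\begin{theorem}[Dynamical Shafarevich Theorem]
\label{thm:pointed}
There is an integer $n=n(N,d,\delta)$ with the following property. For every $K$ and $S$, there are only finitely many $K$-isomorphism classes of systems $(V,H,f)$ of type $(N,d,\delta)$ such that:
\begin{itemize}
\item $(V,H,f)$ has good reduction outside $S$.
\item For some $P\in V(K)$, the set $f^{-n}(P)$ has $d^{Nn}=\deg f^n$ elements and has good reduction outside $S$.
\end{itemize}
For degree $d$ endomorphisms of $\PP^N$ one may take $n=CN^4$, where $C$ is an absolute constant.
\end{theorem}

Every system over $\bar\QQ$ satisfies these hypotheses for suitable $K$ and $S$. If $V$ is an abelian variety, $f=[2]$, $P=0$, and $S$ contains the primes above $2$, then the second hypothesis follows from the first. So Theorem~\ref{thm:pointed} contains Faltings's theorem for polarized abelian varieties. It does not give a new proof, since we use Theorem~\ref{thm:faltings} to control an Albanese variety. That step is not needed for $\PP^N$.

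The second theorem treats arbitrary preperiodic portraits. We use the following higher-dimensional form of the $\star$-condition of \cite{PS,Si}. It imposes nothing extra at ramified points.

\begin{definition}
A set $X$ with good reduction outside $S$ has \emph{$\star$-good reduction outside $S$} if, whenever $f$ is \'etale at $x\in X$, the reduction of $f$ is \'etale at the reduction of $x$ at every prime not above $S$.
\end{definition}

\begin{theorem}
\label{thm:portrait}
There is an integer $e'=e'(N,d,\delta)$ with the following property. For every $K$, $S$ and $s\ge1$, there are only finitely many $K$-isomorphism classes of quadruples $(V,H,f,X)$ such that:
\begin{itemize}
\item $(V,H,f)$ has type $(N,d,\delta)$ and good reduction outside $S$.
\item $X\subset V(\Kbar)$ is Galois invariant, $\#X=s$, and $f(X)\subseteq X$.
\item $X$ has $\star$-good reduction outside $S$.
\item $X$ lies on no effective divisor of degree at most $e'$.
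\end{itemize}
\end{theorem}

By Proposition~\ref{prop:twists}(a), a $K$-isomorphism between degree $d$ endomorphisms of $\PP^N_{R_S}$ lies in $\PGL_{N+1}(R_S)$. So on $\PP^N$ we obtain finiteness modulo $\PGL_{N+1}(R_S)$, as in \cite{Si}.

We deduce both theorems from a statement about points that are integral with respect to the ramification divisor of an iterate.

\begin{theorem}
\label{thm:integral}
There are integers $\ell$ and $e$, depending only on $(N,d,\delta)$, with the following property. For every $K$ and $S$, there are only finitely many $K$-isomorphism classes of systems of type $(N,d,\delta)$ that have good reduction outside $S$ and admit a set $Y\subset V(K)$ such that:
\begin{itemize}
\item For every $\mathfrak p\notin S$, the reduction of $f^\ell$ is \'etale at the reduction of every point of $Y$.
\item $Y$ lies on no effective divisor of degree at most $e$.
\end{itemize}
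For degree $d$ endomorphisms of $\PP^N$ one may take $\ell=2N+2$ and $e=d^{O(N^4)}$.
\end{theorem}

We outline the proof. Some combination of the pullbacks of the ramification divisor is the divisor of a function $u$, and the ratios of the values $u(f^ix)$ for $x\in Y$ are $S$-units. If there were infinitely many systems, then by Laurent's theorem they would contain a dense subset of a family on which these ratios are monomials. In Section~\ref{sec:monomial} we show that the field generated by the functions $u\circ f^i$ is then constant in the family, together with its dynamics. Faltings's theorem shows that the Albanese variety of a suitable \'etale cover is constant too. The heart of the paper is Theorem~\ref{thm:rigid}, which says that these two facts force the whole system to be constant.

\section{Earlier results}

On $\PP^1$, finiteness theorems under conditions on the critical points were proved by Szpiro and Tucker \cite{SzT}, Petsche \cite{Pe}, and Szpiro and West \cite{SW}. Petsche and Stout \cite{PS} introduced the requirement that marked points stay unramified, for quadratic maps. Silverman \cite{Si} proved finiteness for marked sets of weight at least $2d+1$, and showed that this threshold is sharp. For $N=1$ his theorem is stronger than Theorem~\ref{thm:portrait}.

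The closest result in higher dimension is due to Juul, Krieger, Looper and Mavraki \cite{JKLM}. They prove finiteness for endomorphisms of $\PP^N$ with a set $Y$ lying on no hypersurface of degree $2d$, under the hypothesis that no $N+1$ points of $Y\cup f(Y)$ lie on a hyperplane modulo any prime outside $S$. This hypothesis leaves finitely many configurations of points, by the $S$-unit equation, and the map is recovered by interpolation. They ask how their theorem is related to Faltings's. Our hypotheses do not refer to a projective embedding modulo primes, and they place no condition on linear dependences among the reduced points. Neither result contains the other.

For a fixed endomorphism of $\PP^N$, Stout \cite{St} proved that only finitely many twists have good reduction outside $S$. Proposition~\ref{prop:twists} extends this to polarized systems, using the canonical metrics of \cite{Zh}.

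We borrow two further ideas. The first is to apply a finiteness theorem to many solutions of a unit equation at once. This yields a bound that is independent of the unit group, at the cost of finitely many exceptional equations. It goes back to Evertse, Gy\H ory, Stewart and Tijdeman \cite{EGST}, and Evertse \cite{Ev} carried it out with Laurent's theorem. The second is to control a totally invariant divisor by iterating the logarithmic ramification formula, as Broustet and H\"oring \cite{BH} and Yoshikawa \cite{Yo} do.

\section{The Geometry of Polarized Systems}
\label{sec:geometry}

In this section $(V,H,f)$ is a system over $\CC$. The map $f$ is finite and flat of degree $d^N$. We write $R_f$ for its ramification divisor, so the ramification divisor of $f^n$ is $\sum_{i<n}f^{i*}R_f$. The projection formula gives
\begin{equation}
\label{eq:degree}
\deg f^*Z=d^{\operatorname{codim}Z}\deg Z
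\end{equation}
for every cycle $Z$ of pure dimension. Likewise $f^*$ multiplies the positive Hermitian form $\sqrt{-1}\int\eta\wedge\bar\eta\wedge c_1(H)^{N-1}$ on $H^0(V,\Omega^1_V)$ by $d$. Hence
\begin{equation}
\label{eq:sqrt}
\begin{gathered}
\text{the eigenvalues of $f^*$ on $H^0(V,\Omega_V^1)$ and $H^1(V,\Ocal_V)$}\\
\text{have absolute value $\sqrt d$.}
\end{gathered}
\end{equation}

\begin{lemma}
\label{lem:bounded}
Fix the type $(N,d,\delta)$.
\begin{itemize}
\item[(a)] A fixed multiple of $H$ is very ample, and all systems of this type occur in a family over a base of finite type.
\item[(b)] There is a monic polynomial $\chi\in\ZZ[T]$, depending only on the type, such that $\chi(f^*)$ annihilates $\Pic(V)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $R_f\sim K_V-f^*K_V$, so $\deg K_V\le0$ by \eqref{eq:degree}. The cone theorem shows that $K_V+(N+1)H$ is nef, so $\deg K_V\ge-(N+1)\delta$. By Matsusaka's theorem, in the form given in \cite{KM}, a multiple of $H$ depending only on $N$, $H^N$ and $\deg K_V$ is very ample. So $V$ and the graph of $f$ are smooth subvarieties of bounded degree in $\PP^{2N+1}$ and $\PP^{2N+1}\times\PP^{2N+1}$. These form a bounded family.

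(b) By (a), there are finitely many possibilities for the groups $H^1(V,\ZZ)$ and $H^2(V,\ZZ)$ together with the action of $f^*$. Choose monic polynomials $\chi_1$ and $\chi_2$ that annihilate them. Then $\chi_2(f^*)$ maps $\Pic(V)$ into $\Pic^0(V)$, which $\chi_1(f^*)$ kills.
\end{proof}

A vector bundle is \emph{numerically flat} if it and its dual are nef. Such a bundle has a filtration by subbundles whose quotients come from unitary representations of $\pi_1(V)$ \cite[Theorem~1.18]{DPS}.

\begin{lemma}
\label{lem:sheaves}
\leavevmode
\begin{itemize}
\item[(a)] If a nonzero coherent ideal $\Ical\subseteq\Ocal_V$ satisfies $\Ical\subseteq f^*\Ical$, then $\Ical=\Ocal_V$.
\item[(b)] A coherent sheaf $\Mcal$ with $f^*\Mcal\cong\Mcal$ is a numerically flat vector bundle.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The subscheme $Z$ defined by $\Ical$ contains $f^{-1}(Z)$. If $Z$ were nonempty, then $f^{-1}(Z)$ would have the same dimension and, by \eqref{eq:degree}, a larger degree.

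(b) Applying (a) to the first nonzero Fitting ideal of $\Mcal$ shows that $\Mcal$ is locally free. Choose $c$ so that $\Mcal\otimes H^c$ is globally generated. Let $\gamma:C\to V$ be a map from a smooth projective curve, and let $M$ be a line bundle quotient of $\gamma^*\Mcal$. For each $n$ there are a finite cover $\rho:C'\to C$ and a map $\gamma':C'\to V$ with $f^n\gamma'=\gamma\rho$. Then $\rho^*M$ is a quotient of $\gamma'^*\Mcal$, so
\[
\deg M\ge-c\,\frac{\deg\gamma'^*H}{\deg\rho}=-c\,d^{-n}\deg\gamma^*H.
\]
Letting $n\to\infty$ shows that $\Mcal$ is nef. The same argument applies to its dual.
\end{proof}

We need the following theorem of Meng \cite{Me}, in the form stated in \cite[Theorem~1.1]{Yo}. The variety $V$ has a finite cover $V''$, \'etale in codimension one, whose Albanese map is surjective with rationally connected general fiber. Since $V$ is smooth, the cover is \'etale. The Albanese map of $V''$ then induces an isomorphism of fundamental groups \cite[Theorem~5.2]{Ko}. In particular, $\pi_1(V)$ is virtually abelian.

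For $m\ge1$, let $V_m\to V$ be the finite \'etale cover given by the subgroup of $\pi_1(V)$ generated by all $m$th powers. It is the largest connected Galois \'etale cover whose group has exponent dividing $m$. We call $m$ \emph{admissible} if the Albanese map
\[
\alpha:V_m\longrightarrow A=\Alb(V_m)
\]
is surjective with rationally connected general fiber. Any sufficiently divisible $m$ is admissible, because $V_m$ then covers $V''$ and is obtained from it by pulling back an isogeny of $\Alb(V'')$.

Let $m$ be admissible. Then $\pi_1(V_m)=\pi_1(A)$ is abelian. Homomorphisms send $m$th powers to $m$th powers, so $f$ lifts to a map $f':V_m\to V_m$, polarized by the pullback of $H$. It induces a map $g:A\to A$. By \eqref{eq:sqrt}, the eigenvalues of $dg$ on $\Lie A$ have absolute value $\sqrt d$. So $g$ has a fixed point, and with that point as origin it is an isogeny. Torsion points of order prime to $\deg g$ are periodic. Hence the smooth, rationally connected, $f'$-periodic fibers of $\alpha$ are Zariski dense in $V_m$.

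\begin{lemma}
\label{lem:fields}
\leavevmode
\begin{itemize}
\item[(a)] Suppose that $V$ is rationally connected and that a nonzero vector field $\xi$ satisfies $df(\xi)=\lambda\,\xi\circ f$ with $\lambda\in\CC$. Then $|\lambda|=d$.
\item[(b)] On any system, a vector field with $df(\xi)=\xi\circ f$ is zero.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $\lambda\ne0$, since $f$ is generically \'etale. As $V$ is simply connected, $f^*H\cong H^d$ and $H^1(V,\Ocal_V)=0$. So if we embed $V$ by the complete linear system of a multiple of $H$, then $\xi$ is induced by a nonscalar matrix $a$. Let
\[
T_x(\rho)=\frac1{2\pi}\int_0^{2\pi}\log\bigl\|\exp(\rho e^{i\theta}a)x\bigr\|\,d\theta
\]
be the Nevanlinna--Cartan characteristic of the integral curve $\gamma_x(\tau)=\exp(\tau a)x$. We have $f(\gamma_x(\tau))=\gamma_{f(x)}(\lambda\tau)$, so functoriality of the characteristic gives
\[
d\,T_x(\rho)=T_{f(x)}(|\lambda|\rho)+O(1).
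\]
Since $V$ spans its ambient space, the Jordan form of $a$ determines the growth of $T_x$ for all $x$ in a dense open subset of $V$. If $a$ has one eigenvalue, then $T_x(\rho)\sim c\log\rho$. Otherwise $T_x(\rho)\sim c\rho$. In both cases $c>0$ is independent of $x$. The displayed formula rules out the first case, and in the second it gives $|\lambda|=d$.

(b) Pull $\xi$ back to $V_m$ with $m$ admissible. Its image in $\Lie A$ is fixed by $dg$, so it vanishes, and $\xi$ is tangent to the fibers of $\alpha$. By (a), applied to iterates of $f'$, it vanishes on a dense set of periodic fibers.
\end{proof}

\section{A Rigidity Theorem}
\label{sec:rigid}

We express the constancy of a family by lifting derivations to its generic fiber. Let $L$ be a field that is abstractly isomorphic to $\CC$, so that Section~\ref{sec:geometry} applies to systems over $L$. Let $\partial$ be a derivation of $L$, possibly zero. A \emph{lift} of $\partial$ to an $L$-variety is a derivation of its structure sheaf that restricts to $\partial$ on $L$. Given a subfield $E\subseteq L(V)$, we call a prime divisor \emph{horizontal} if its valuation is trivial on $E$.

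\begin{theorem}
\label{thm:rigid}
Let $(V,H,f)$ be a system over $L$. Let $E$ be a field with $L\subseteq E\subseteq L(V)$ that is algebraically closed in $L(V)$ and satisfies $f^*E\subseteq E$. Assume that:
\begin{itemize}
\item[(i)] The divisors $f^{i*}R_f$ for $i\ge0$ have altogether only finitely many horizontal components.
\item[(ii)] $\partial$ extends to a derivation $D_0$ of $E$ that commutes with $f^*$.
\item[(iii)] $\partial$ lifts to $A=\Alb(V_m)$ for some admissible $m$.
\end{itemize}
Then $\partial$ has a lift to $V$ that commutes with $f^*$ and agrees with $D_0$ on $E$.
\end{theorem}

We use the following positivity theorem. See \cite[Theorem~2.11]{CP1} together with \cite[\S3]{CP2}, or \cite[\S5]{ACSS}.

\begin{theorem}[Campana--P\u aun]
\label{thm:CP}
Let $\pi:\tilde V\to W$ be a surjective morphism with connected fibers between smooth complex projective varieties. Let $\Sigma$ be a reduced simple normal crossings divisor whose components dominate $W$, and let $K_\pi=-c_1(\ker d\pi)$ be the canonical class of the foliation defined by $\pi$. If $K_{\tilde V}+\Sigma$ is pseudo-effective on the general fiber, then $K_\pi+\Sigma$ is pseudo-effective.
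\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
The field $E$ is algebraic over $f^*E$. So a prime divisor $Q$ is horizontal if and only if $f(Q)$ is. Let $\Delta$ be the reduced sum of the horizontal components in (i). Then $f^{-1}(\Delta)\subseteq\Delta$, and counting components gives $f^{-1}(\Delta)=\Delta$.

\Step{1}{The derivation $D_0$ extends locally}
Let $\Dcal$ be the $L(V)$-vector space of pairs $(c,D)$, where $c\in L(V)$ and $D$ is a derivation of $L(V)$ with $D|_L=c\partial$. Call a pair \emph{regular} on an open set if $c$ is regular there and $D$ preserves both $\Ocal_V$ and the ideal of $\Delta$. The regular pairs form a coherent reflexive sheaf. Let $\Fcal^+$ be its saturated subsheaf of pairs with $D|_E=cD_0$, and let $\Fcal\subseteq T_V$ be the kernel of $c:\Fcal^+\to\Ocal_V$. Both are reflexive. The ideal $\Ical=c(\Fcal^+)$ is nonzero, because $D_0$ extends to the field $L(V)$.

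Define $f^\sharp(c,D)=(f^*c,D')$, where $D'$ is the unique derivation with $D'f^*=f^*D$. The linearization of $f^\sharp$ is an isomorphism $f^*\Dcal\to\Dcal$. It preserves the condition $D|_E=cD_0$, since by (ii) the derivations $D'$ and $(f^*c)D_0$ then agree on $f^*E$, and hence on $E$. As $f$ is flat, we may thus view $f^*\Fcal^+$ as a reflexive subsheaf of $\Dcal$ with the same generic fiber as $\Fcal^+$. We claim that
\begin{equation}
\label{eq:inclusion}
\Fcal^+\subseteq f^*\Fcal^+.
\end{equation}

It suffices to check this at a prime divisor $Q$. Choose \'etale coordinates $z_1,\dots,z_N$ at the generic point of $f(Q)$, with $z_1$ a local equation for $f(Q)$. If $f(Q)\not\subset\Delta$, then the regular pairs at $f(Q)$ form a free module with coordinates $c,Dz_1,\dots,Dz_N$, and $\Fcal^+$ is a direct summand of it. So the stalk of $f^*\Fcal^+$ at $Q$ consists of the pairs with $D|_E=cD_0$ for which $c$ and all $D(f^*z_i)$ are regular at $Q$. Sections of $\Fcal^+$ have this property. If $f(Q)\subset\Delta$, the same description holds with $D(f^*z_1)/f^*z_1$ in place of $D(f^*z_1)$. This is again regular for sections of $\Fcal^+$, because $Q\subset\Delta$. This proves \eqref{eq:inclusion}.

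Applying $c$ to \eqref{eq:inclusion} gives $\Ical\subseteq f^*\Ical$. So $\Ical=\Ocal_V$ by Lemma~\ref{lem:sheaves}(a), and we have an exact sequence
\begin{equation}
\label{eq:extension}
0\longrightarrow\Fcal\longrightarrow\Fcal^+\longrightarrow\Ocal_V\longrightarrow0.
\end{equation}
Also \eqref{eq:inclusion} restricts to an inclusion $\Fcal\subseteq f^*\Fcal$, which is the map given by $df$.

\Step{2}{The inclusion $\Fcal\subseteq f^*\Fcal$ is an equality}
We may assume that $E\ne L(V)$, since otherwise $\Fcal=0$. Let $W$ be a smooth projective variety with function field $E$. Choose a birational morphism $\mu:\tilde V\to V$, with $\tilde V$ smooth and projective, such that $\pi:\tilde V\to W$ is a morphism and the union of $\mu^{-1}(\Delta)$ with the exceptional locus is a simple normal crossings divisor. Let $\Sigma$ be the sum of the horizontal components of this divisor, and put $\Lambda=K_{\tilde V}+\Sigma$. We show that $\Lambda$ is pseudo-effective on the general fiber of $\pi$.

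Since $\mu^*H$ is big, there are an integer $b$ and an effective divisor $\Theta\sim\Lambda+b\mu^*H$. Given $n\ge1$, choose a smooth projective variety $\hat V$ with a birational morphism $\nu:\hat V\to\tilde V$ and a morphism $\psi:\hat V\to\tilde V$ such that $\mu\psi=f^n\mu\nu$. Put
\[
\Gamma_\nu=\Ram(\nu)-\nu^*\Sigma,\qquad\Gamma_\psi=\Ram(\psi)-\psi^*\Sigma.
\]
Then $K_{\hat V}\sim\nu^*\Lambda+\Gamma_\nu\sim\psi^*\Lambda+\Gamma_\psi$, and therefore
\begin{equation}
\label{eq:push}
\psi^*(\Lambda+bd^{-n}\mu^*H)\equiv\nu^*\Theta+\Gamma_\nu-\Gamma_\psi.
\end{equation}

Let $\hat Q$ be a prime divisor on $\hat V$ such that $Q=\psi(\hat Q)$ is a horizontal divisor. There are two cases.
\begin{itemize}
\item If $Q\subset\Sigma$, then $\hat Q$ has coefficient $-1$ in $\Gamma_\psi$. Its coefficient in $\Gamma_\nu$ is at least $-1$, because $(\tilde V,\Sigma)$ is log canonical.
\item If $Q\not\subset\Sigma$, then $\mu(Q)$ is a horizontal divisor not contained in $\Delta$. The same is true of $\mu\nu(\hat Q)$, because $f^n$ is finite and $f^{-n}(\Delta)=\Delta$. By the definition of $\Delta$, the map $f^n$ is unramified along $\mu\nu(\hat Q)$. So both coefficients are $0$.
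\end{itemize}
Thus the horizontal part of $\psi_*(\Gamma_\nu-\Gamma_\psi)$ is effective. We push \eqref{eq:push} forward by $\psi$ and restrict to a very general fiber of $\pi$. This shows that $\Lambda+bd^{-n}\mu^*H$ is pseudo-effective on that fiber for every $n$, and hence so is $\Lambda$. By semicontinuity the same holds on every smooth fiber.

By Theorem~\ref{thm:CP}, the class $\mu_*(K_\pi+\Sigma)=\mu_*K_\pi+\Delta$ is pseudo-effective. The components of $\Delta$ are horizontal, so they are generically transverse to the foliation. Requiring tangency to $\Delta$ therefore lowers the first Chern class of the foliation by exactly $\Delta$. Hence $\mu_*K_\pi+\Delta=-c_1(\Fcal)$, and $\deg c_1(\Fcal)\le0$.

The determinant of $\Fcal\subseteq f^*\Fcal$ vanishes on an effective divisor. By \eqref{eq:degree} its degree is $(d-1)\deg c_1(\Fcal)\le0$, so it is zero. Both sheaves are reflexive, so $\Fcal=f^*\Fcal$. Then \eqref{eq:extension} gives $\Fcal^+=f^*\Fcal^+$ as well.

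\Step{3}{The action of $f$ on cohomology}
By Step 2, pullback by $f$ defines an $L$-linear operator $\Phi$ on the cohomology of $\Fcal$ and $\Fcal^+$. Let $\Fcal'\subseteq T_{V_m}$ be the pullback of $\Fcal$ to $V_m$. We also write $\Phi$ for the operators defined by $f'$.

The map $d\alpha:\Fcal'\to\Lie A\otimes\Ocal$ intertwines the isomorphisms $df'$ and $dg$. So its kernel $\Gcal$ and its cokernel are isomorphic to their pullbacks by $f'$, and they are numerically flat bundles by Lemma~\ref{lem:sheaves}(b). The cokernel is a quotient of a trivial bundle and has numerically trivial determinant, so it defines a constant map to a Grassmannian. Thus there is a $dg$-stable subspace $U\subseteq\Lie A$ with an exact sequence
\begin{equation}
\label{eq:albanese}
0\longrightarrow\Gcal\longrightarrow\Fcal'\longrightarrow U\otimes\Ocal\longrightarrow0.
\end{equation}
On $U$ we have $\Phi=dg^{-1}$, whose eigenvalues have absolute value $d^{-1/2}$. We claim that
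\begin{equation}
\label{eq:claim}
\text{$1$ is not an eigenvalue of $\Phi$ on $H^0(V_m,\Gcal)$ or on $H^1(V_m,\Gcal)$.}
\end{equation}

Since $\pi_1(V_m)$ is abelian, a numerically flat bundle on $V_m$ is an iterated extension of unitary flat line bundles. In particular, its nonzero sections vanish nowhere. Define
\[
\Gcal_0=\Gcal,\qquad U_j=H^0(V_m,\Gcal_j),\qquad\Gcal_{j+1}=\Gcal_j/(U_j\otimes\Ocal).
\]
The operator $\Phi$ is injective on $U_j$, hence bijective. By induction, each $\Gcal_j$ is isomorphic to its pullback and is numerically flat. The process stops at a bundle $\Gcal_k$ with no sections.

This last bundle also has $H^1=0$. Indeed, let $M$ be the flat line bundle of a nontrivial unitary character $\varrho$. By Hodge theory, $H^1(V_m,M)$ is a summand of $H^1(\pi_1(V_m),\varrho)$, which vanishes because the group is abelian. So there are no nonsplit extensions between distinct unitary flat line bundles, and $\Gcal_k$ is a direct sum of iterated self-extensions of such bundles. The trivial line bundle does not occur, as $\Gcal_k$ has no sections. Hence $H^1(V_m,\Gcal_k)=0$.

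It follows that for $i=0,1$, every eigenvalue of $\Phi$ on $H^i(V_m,\Gcal)$ occurs on some $U_j\otimes H^i(V_m,\Ocal)$. Let $V_0$ be a smooth rationally connected fiber of $\alpha$, of period $q$, on which $\Gcal\to T_{V_m}$ is generically injective. The bundles $\Gcal_j$ become trivial on the simply connected variety $V_0$. So $U_j$ is a $\Phi^q$-stable subquotient of
\[
H^0(V_0,\Gcal|_{V_0})\subseteq H^0(V_0,T_{V_0}).
\]
On this space $\Phi^q$ is characterized by $df'^q(\Phi^q\xi)=\xi\circ f'^q$. By Lemma~\ref{lem:fields}(a), its eigenvalues have absolute value $d^{-q}$. So those of $\Phi$ on $U_j$ have absolute value $d^{-1}$. By \eqref{eq:sqrt}, those on $U_j\otimes H^1(V_m,\Ocal)$ have absolute value $d^{-1/2}$. This proves \eqref{eq:claim}.

\Step{4}{An invariant splitting}
Let $\kappa\in H^1(V,\Fcal)$ be the class of \eqref{eq:extension}. It is fixed by $\Phi$, since $\Fcal^+=f^*\Fcal^+$. Its pullback $\kappa'\in H^1(V_m,\Fcal')$ is represented by the differences $D_i-D_j$ of local lifts of $\partial$. Let $\partial_A$ be a lift as in (iii). The maps $D_i\alpha^*-\alpha^*\partial_A$ are local sections of $\alpha^*T_A$, with coboundary $d\alpha(D_i-D_j)$. So $\kappa'$ maps to zero in $H^1(V_m,\Lie A\otimes\Ocal)$, and hence in its direct summand $H^1(V_m,U\otimes\Ocal)$.

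Thus $\kappa'$ is a fixed vector of $\Phi$ in the image of $H^1(V_m,\Gcal)$. It vanishes by \eqref{eq:claim}. Pullback by a finite \'etale cover is injective on cohomology, so $\kappa=0$.

The global sections of $\Fcal^+$ with $c=1$ therefore form a nonempty affine space over $H^0(V,\Fcal)$, on which $\Phi$ acts by an affine map. By \eqref{eq:albanese} and \eqref{eq:claim}, the linear part of this map does not have $1$ as an eigenvalue. So it has a fixed point $(1,D)$, and $D$ is the required lift.
\end{proof}

\section{Families with Monomial Units Are Constant}
\label{sec:monomial}

In this section we assume that $H$ is very ample. Then every effective divisor of degree at most $b$ is dominated by a member of $|bH|$, since a subvariety of degree $k$ in projective space is cut out set-theoretically by hypersurfaces of degree $k$.

Fix $\chi$ as in Lemma~\ref{lem:bounded}(b), and put $\ell=2N+1+\deg\chi$. There is a rational function $u$ on $V$, unique up to a scalar, with
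\begin{equation}
\label{eq:u}
\divisor(u)=\chi(f^*)R_f.
\end{equation}
We write $y_i=u\circ f^i$. If $f^\ell$ is \'etale at $x$, then $y_0,\dots,y_{2N}$ are regular and nonzero at $x$.

\begin{proposition}
\label{prop:monomial}
There is an integer $e_0=e_0(N,d,\delta)$ with the following property. Let $k$ be an algebraically closed field, let $L$ be an algebraic closure of $k(t)$, and assume that $L\cong\CC$. Put $\partial=t\,d/dt$. Let $(V,H,f)$ be a system of type $(N,d,\delta)$ over $L$ with $H$ very ample, and let $Y\subset V(L)$. Assume that:
\begin{itemize}
\item[(i)] $f^\ell$ is \'etale along $Y$, and $Y$ lies on no member of $|e_0H|$.
\item[(ii)] $y_i(x)\in k^*\cdot t^{\ZZ}$ for all $x\in Y$ and $0\le i\le2N$.
\item[(iii)] $\partial$ lifts to $\Alb(V_m)$ for some admissible $m$.
\end{itemize}
Then $\partial$ has a lift to $V$ that commutes with $f^*$.
\end{proposition}

\begin{proof}
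Let $r\le N$ be the least integer for which $y_0,\dots,y_r$ are algebraically dependent over $L$. Let $E$ be the algebraic closure of $L(y_0,\dots,y_{r-1})$ in $L(V)$. Then $f^*E\subseteq E$, and $E$ contains every $y_i$.

If $Q$ is horizontal, then $\ord_Q(y_i)=0$ for all $i$. By \eqref{eq:u}, the sequence $\ord_Q(f^{i*}R_f)$ satisfies the linear recurrence with characteristic polynomial $\chi$. It vanishes identically unless one of its first $\deg\chi$ terms is nonzero. So hypothesis (i) of Theorem~\ref{thm:rigid} holds. If $r=0$, then $E=L$ and that theorem applies at once. We assume from now on that $r\ge1$.

\Step{1}{The relation among the $y_i$ has monomial coefficients}
Let $\Psi=\sum_I\alpha_IT^I\in L[T_0,\dots,T_r]$ be the irreducible polynomial with $\Psi(y_0,\dots,y_r)=0$. Here $I$ runs over the multi-indices with $\alpha_I\ne0$. Applying $f^{j*}$ gives $\Psi(y_j,\dots,y_{j+r})=0$ for all $j\ge0$.

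The degree of $R_f$ is bounded in terms of the type. So the polar divisors of $y_0,\dots,y_r$ have total degree at most some $b=b(N,d,\delta)$. We can thus write $y_i=s_i/s$ with $s,s_i\in H^0(V,bH)$, and B\'ezout's theorem gives $\deg\Psi\le b^N\delta$.

Embed $L$ in the field of Puiseux series in $t$ over $k$. Let $\beta_I\in k^*\cdot t^{w_I}$ be the leading term of $\alpha_I$. For $a\in\QQ^{r+1}$, put
\[
\Psi_a=\sum\beta_IT^I,\qquad\text{summed over those $I$ that minimize $w_I+I\cdot a$.}
\]
The number of distinct polynomials $\Psi_a$ is bounded in terms of the type. Let $B$ be the sum of the zero divisors of all nonzero functions of the form $\Psi_a(y_j,\dots,y_{j+r})$ with $0\le j\le r$. Each summand has degree at most $d^Nb\delta\deg\Psi$. We take $e_0$ to be the resulting bound for $\deg B$.

By (i), there is a point $x\in Y$ outside $B$. Write $y_i(x)=c_it^{a_i}$ with $c_i\in k^*$. Fix $0\le j\le r$, and let $a=(a_j,\dots,a_{j+r})$. The lowest order terms in the identity $\Psi(y_j(x),\dots,y_{j+r}(x))=0$ show that $\Psi_a(y_j,\dots,y_{j+r})$ vanishes at $x$. Since $x\notin B$, this function is identically zero. So $\Psi$ divides $\Psi_a$, and comparing degrees shows that they are proportional. After rescaling, we conclude that $\Psi=\sum_I\beta_IT^I$, and that for each $0\le j\le r$,
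\begin{equation}
\label{eq:windows}
w_I+I\cdot(a_j,\dots,a_{j+r})\quad\text{is independent of $I$.}
\end{equation}

\Step{2}{A shift-invariant choice of exponents}
Let $G_0=\QQ^{r+1}$. Let $G_1\subseteq G_0$ be the subspace of vectors $(c,b_0,\dots,b_{r-1})$ for which there is a $b_r\in\QQ$ such that
\[
cw_I+I\cdot(b_0,\dots,b_r)\quad\text{is independent of $I$.}
\]
The irreducible polynomial $\Psi$ involves $T_r$ and is not a multiple of $T_r$. So $b_r$ is unique, and we have a linear map
\[
\sigma:G_1\to G_0,\qquad\sigma(c,b_0,\dots,b_{r-1})=(c,b_1,\dots,b_r).
\]
Put $G_{j+1}=\sigma^{-1}(G_j)$. This is a decreasing chain of subspaces, and it is constant as soon as two consecutive terms agree. By \eqref{eq:windows}, the space $G_{r+1}$ contains $(1,a_0,\dots,a_{r-1})$. Since $\dim G_0=r+1$, the chain has become constant by then, so $\sigma(G_{r+1})\subseteq G_{r+1}$.

The coordinate $c$ is a nonzero $\sigma$-invariant linear form on $G_{r+1}$. Hence $1$ is an eigenvalue of $\sigma$. An eigenvector has the form $(c,\lambda,\dots,\lambda)$ with $(c,\lambda)\ne(0,0)$, and
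\begin{equation}
\label{eq:weights}
cw_I+\lambda|I|\quad\text{is independent of $I$,}
\end{equation}
where $|I|$ is the total degree.

\Step{3}{Application of Theorem~\ref{thm:rigid}}
Let $D_0$ be the derivation of $E$ that extends $c\partial$ and satisfies $D_0y_i=\lambda y_i$ for $i<r$. We apply it to $\Psi(y)=0$, where $y=(y_0,\dots,y_r)$. Since $\partial\beta_I=w_I\beta_I$, this gives
\[
\sum_I(cw_I+\lambda|I|)\beta_Iy^I+\frac{\partial\Psi}{\partial T_r}(y)\,(D_0y_r-\lambda y_r)=0.
\]
The sum vanishes by \eqref{eq:weights}, so $D_0y_r=\lambda y_r$. Thus $D_0f^*$ and $f^*D_0$ agree on $L(y_0,\dots,y_{r-1})$, and hence on $E$.

By Theorem~\ref{thm:rigid}, the derivation $D_0$ extends to a lift $D$ of $c\partial$ that commutes with $f^*$. If $c=0$, then $D$ is an invariant vector field. In that case $D=0$ by Lemma~\ref{lem:fields}(b), so $\lambda=0$, a contradiction. Hence $c\ne0$, and $c^{-1}D$ is the desired lift.
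\end{proof}

\begin{remark}
\label{rem:explicit}
For $(\PP^N,\Ocal(1))$ we may take $\chi=T-d$. Then $\ell=2N+2$ and $b\le(N+1)d^{N+2}$. So $\deg\Psi\le d^{O(N^2)}$, and $\Psi$ has $M\le d^{O(N^3)}$ terms. The polynomial $\Psi_a$ is determined by the affine span of the points $(I,w_I)$ that occur in it, and at most $r+2$ of these points are needed to span. So there are at most $M^{N+2}$ polynomials $\Psi_a$, and $e_0\le d^{O(N^4)}$. All implied constants are absolute.
\end{remark}

\section{Good Models and Twists}

\begin{proposition}
\label{prop:twists}
\leavevmode
\begin{itemize}
\item[(a)] A $K$-isomorphism between two systems with good models at $\mathfrak p$ extends to an isomorphism of the models.
\item[(b)] A $\Kbar$-isomorphism class contains only finitely many $K$-isomorphism classes of systems with good reduction outside $S$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) We identify the two systems, and let $\Vcal_1$ and $\Vcal_2$ be the models. The assertion may be checked after a finite extension of $K$. Replacing $H$ by a multiple, we have $f^*H-dH\in\Pic^0(V)$. By \eqref{eq:sqrt}, the map $f^*-d$ is an isogeny of $\Pic^0(V)$. So we can change $H$ within its numerical class to obtain $f^*H\cong H^d$.

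Each $\Vcal_i$ is regular, and its special fiber is an integral principal divisor. So $H$ extends to a line bundle $\Hcal_i$, which is ample because numerical equivalence specializes. The isomorphism $f^*H\cong H^d$ extends to $\Vcal_i$ after multiplication by a scalar. Let $\varphi$ be the logarithm of the ratio of the two model metrics on $H$. It is a bounded function on $V(\Kbar_{\mathfrak p})$, and $\varphi\circ f-d\varphi$ is constant. Hence $\varphi$ is constant.

The special fibers are reduced, so $H^0(\Vcal_i,\Hcal_i^k)$ is the unit ball of the supremum norm. The two section rings therefore agree after rescaling, and taking $\operatorname{Proj}$ gives $\Vcal_1=\Vcal_2$.

(b) Fix one such system, and let $G$ be its automorphism group over $\Kbar$. It preserves an ample class, so it is an algebraic group of finite type. Its Lie algebra is zero by Lemma~\ref{lem:fields}(b), so $G$ is finite. Enlarge $S$ to contain the primes dividing $\#G$.

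Let $\phi$ be a $\Kbar$-isomorphism from our system to another one with good reduction outside $S$. Its field of definition has degree at most $\#G$ over $K$. Let $\tau$ belong to an inertia group above a prime $\mathfrak p\notin S$ of residue characteristic $p$. By (a), the element $\phi^{-1}\phi^\tau\in G$ extends to the good model, and it is the identity on the special fiber. It therefore has $p$-power order on every infinitesimal thickening of that fiber. Its order is prime to $p$, so it is the identity.

Thus the field of definition of $\phi$ is unramified outside $S$. By the Hermite--Minkowski theorem, all such $\phi$ are defined over one finite Galois extension $K'/K$. The $K$-isomorphism classes then inject into the finite set $H^1(\Gal(K'/K),G(K'))$.
\end{proof}

\section{Dynamical Shafarevich Finiteness Holds in Every Dimension}

We use Laurent's theorem \cite{La} in the following form. The Zariski closure of any subset of a finitely generated subgroup of $(\CC^*)^k$ is a finite union of translates of subtori.

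By Lemma~\ref{lem:bounded}(a), in all three proofs we may replace $H$ by a fixed multiple, adjust $\delta$, and assume that $H$ is very ample.

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
Take $\ell$ and $e_0$ from Section~\ref{sec:monomial}, and put $e=e_0\delta$. The values for $\PP^N$ come from Remark~\ref{rem:explicit}. A set $Y$ as in the theorem lies on no member of $|e_0H|$. By linear algebra, the same is true of some points $x_1,\dots,x_\nu\in Y$, where $\nu$ is a fixed upper bound for $h^0(V,e_0H)$ and repetitions are allowed.

We first check that
\begin{equation}
\label{eq:units}
u_{ij}:=\frac{u(f^ix_j)}{u(x_1)}\in R_S^*\qquad\text{for $0\le i\le2N$ and $1\le j\le\nu$.}
\end{equation}
We may take $u\in K(V)$. Let $\mathfrak p\notin S$, and let $\Rcal$ be the divisor of the Jacobian of $f$ on the good model. On that model, $\divisor(u)-\chi(f^*)\Rcal$ equals $c$ times the special fiber for some integer $c$. By hypothesis, the section $f^ix_j$ misses the support of $\chi(f^*)\Rcal$. So $\ord_{\mathfrak p}u(f^ix_j)=c$ for all $i$ and $j$, which proves \eqref{eq:units}.

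Suppose that the theorem is false, and embed $\Kbar$ in $\CC$. By Proposition~\ref{prop:twists}(b), there is an infinite sequence of systems satisfying the hypotheses, no two of which are isomorphic over $\Kbar$, or equivalently over $\CC$. By Lemma~\ref{lem:bounded}(a), the tuples $(V,H,f,x_1,\dots,x_\nu)$ are the fibers of one family over a complex base of finite type, at points $z_1,z_2,\dots$. Let $Z$ be a minimal closed subset of the base containing infinitely many of these points, and discard the others. Then $Z$ is irreducible, and each nonempty open subset of $Z$ contains all but finitely many of our points.

Let $L$ be an algebraic closure of $\CC(Z)$. It is abstractly isomorphic to $\CC$. From now on, $(V,H,f,x_1,\dots,x_\nu)$ denotes the generic fiber over $L$. We verify the hypotheses of Proposition~\ref{prop:monomial}.

\Step{1}{General position}
Hypothesis (i) holds at a dense set of points of $Z$. If it failed on the generic fiber, it would fail over a nonempty open set. So it holds on the generic fiber.

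\Step{2}{The units are monomials}
Normalize $u$ by $u(x_1)=1$. The $u_{ij}$ are then rational functions on $Z$. They define a rational map to a torus, and by \eqref{eq:units} this map sends a dense set of points into a finitely generated group. By Laurent's theorem, the closure of the image is a translate of a subtorus. We pull back coordinates on that subtorus and extend them to a transcendence basis $t_1,\dots,t_h$ of $\CC(Z)$ over $\CC$. Every $u_{ij}$ is a complex constant times a Laurent monomial in $t_1,\dots,t_h$.

So for each $a\le h$, hypothesis (ii) holds with $t=t_a$ and with $k$ the algebraic closure of $\CC(t_b:b\ne a)$ in $L$. The corresponding derivation is $\partial_a=t_a\,\partial/\partial t_a$.

\Step{3}{The Albanese variety is constant}
Choose an admissible $m$ for $V$. The cover $V_m$ and the variety $A=\Alb(V_m)$, with a polarization, spread out over an irreducible variety $Z'$ that is \'etale over $Z$. The \'etale fundamental group is constant in smooth projective families in characteristic $0$. So the fiber of the resulting abelian scheme above $z_i$ is $\Alb(W_m)$, where $W$ is the $K$-variety underlying the $i$th system.

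The rational point $x_1\in W(K)$ determines a unique $K$-model of the cover $W_m$ with a rational point above $x_1$. Let $\mathfrak p\notin S$ be prime to $m$. The Galois group of the cover has order prime to $\mathfrak p$. By Grothendieck's specialization theorem \cite[Expos\'e~X]{SGA}, the pointed cover extends to a finite \'etale cover of the good model over the strict henselization at $\mathfrak p$. So the first \'etale cohomology of $W_m$ is unramified at $\mathfrak p$, and $\Alb(W_m)$ has good reduction at $\mathfrak p$ by the N\'eron--Ogg--Shafarevich criterion \cite{SeT}.

By Theorem~\ref{thm:faltings}, these abelian varieties fall into finitely many isomorphism classes. An abelian variety has only finitely many polarizations of a given degree up to automorphism \cite{NN}. So the map from $Z'$ to the moduli space of polarized abelian varieties takes finitely many values on a dense set, and is constant. Hence $A$ is obtained by base change from $\CC$ to $L$, and every $\partial_a$ lifts to $A$. This is hypothesis (iii).

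\Step{4}{The family is constant}
By Proposition~\ref{prop:monomial}, every $\partial_a$ has a lift to $V$ that commutes with $f^*$. We spread these lifts out over a smooth irreducible variety $Z''$ that is \'etale over $Z$ and on which $\partial_1,\dots,\partial_h$ form a basis of the tangent bundle. They become $f$-invariant vector fields on the total space of the family.

The family is proper, so the flows of these vector fields give biholomorphic maps between any fiber and all nearby fibers. These maps are algebraic, commute with $f$, and preserve $c_1(H)$. Since $Z''(\CC)$ is connected, all systems over $Z''$ are isomorphic. But the image of $Z''$ contains infinitely many of the $z_i$, which is a contradiction.
\end{proof}

We record a consequence of the Hermite--Minkowski theorem. If a Galois invariant set of size $s$ has good reduction outside $S$, then the inertia groups outside $S$ act trivially on it. So its points are defined over a number field $K'$ that depends only on $K$, $S$ and $s$.

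\begin{proof}[Proof of Theorem~\ref{thm:pointed}]
Choose $n\ge\ell$ with $d^n>e$. For $\PP^N$, a suitable absolute constant times $N^4$ will do. Let $Y=f^{-n}(P)$. Its points are defined over a fixed field $K'$.

On a good model, $f^n$ pulls an ample bundle back to an ample bundle. So it is finite, and flat of degree $d^{Nn}$. The reduction of $P$ has $d^{Nn}$ distinct preimages, so $f^n$ is \'etale at all of them, and hence so is $f^\ell$.

Let $B$ be an effective divisor of degree at most $e$. The pullback by $f^n$ of the linear system of hyperplane sections through $P$ has finite base locus $Y$. So $N-1$ general members of it meet $B$ in a finite set, and
\[
\#(Y\cap B)\le d^{(N-1)n}e<d^{Nn}=\#Y.
\]
Thus Theorem~\ref{thm:integral} applies over $K'$ and leaves finitely many $\Kbar$-isomorphism classes. Proposition~\ref{prop:twists}(b) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:portrait}]
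Let $e'$ be the sum of $e$ and an upper bound for the degree of the ramification divisor of $f^\ell$. Let $Y\subseteq X$ be the set of points at which $f^\ell$ is \'etale. Then $Y$ lies on no divisor of degree at most $e$, and its points are defined over a fixed field $K'$.

For $x\in Y$, the points $x,f(x),\dots,f^{\ell-1}(x)$ belong to $X$, and $f$ is \'etale at each of them. By the $\star$-condition, the reduction of $f^\ell$ is \'etale at the reduction of $x$. Theorem~\ref{thm:integral} over $K'$ and Proposition~\ref{prop:twists}(b) now leave finitely many systems $(V,H,f)$.

For each of them, $X$ is contained in the closed set where $f^{s+s!}=f^s$. This set contains no curve, since the two maps pull $H$ back to different multiples of itself. So it is finite, and there are finitely many choices for $X$.
\end{proof}

\section{General Position Alone Does Not Give Finiteness}

In \cite[\S8]{Si} it is suggested that finiteness on $\PP^N$ might hold for triples $(f,Y,X)$ with $X=Y\cup f(Y)$, once $Y$ is general enough to determine a map of degree $d$. This determination property holds when $Y$ lies on no hypersurface of degree $2d$. The next example shows that some further condition modulo primes is needed. It also shows that one cannot take $\ell=1$ in Theorem~\ref{thm:integral}.

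\begin{proposition}
Let $N\ge2$, $d\ge2$ and $e\ge1$. There are a finite set $S$, a finite set $Y\subset\PP^N(\QQ)$ lying on no hypersurface of degree at most $e$, and infinitely many pairwise nonconjugate endomorphisms $f$ of degree $d$ with the following properties. Both $f$ and $Y\cup f(Y)$ have good reduction outside $S$, and $f$ is \'etale along $Y$ modulo every prime outside $S$.
\end{proposition}

\begin{proof}
For $a\in\ZZ$, the map
\[
f_a(x_1,\dots,x_N)=(x_1^d+a,\;x_2^d,\;\dots,\;x_N^d)
\]
extends to an endomorphism of $\PP^N_{\ZZ}$. The eigenvalues of its differential at fixed points are unbounded as $a$ varies, so these maps represent infinitely many conjugacy classes.

Choose $Y$ to consist of integer points with nonzero coordinates whose second coordinates are distinct primes. At each stage the available points are Zariski dense, so we can arrange that $Y$ lies on no hypersurface of degree at most $e$. The second coordinates of the points of $Y\cup f_a(Y)$ are distinct integers that do not depend on $a$. Let $S$ contain the primes dividing their differences, the primes dividing $d$, and the primes dividing a coordinate of a point of $Y$.
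\end{proof}

\section{Possible Generalizations}

The portraits in the last example are not preperiodic, and we do not know the answer to the following question.

\begin{question}
Does Theorem~\ref{thm:portrait} remain true for $N\ge2$ if $\star$-good reduction is weakened to good reduction?
\end{question}

The difficulty is that a collision of two points is a condition of codimension $N$. For $N\ge2$, forbidding collisions does not by itself produce $S$-units.

Our theorems are ineffective, since they rest on those of Laurent and Faltings, and we have made no attempt to optimize the level $n$. It would be interesting to know whether an absolute constant suffices on $\PP^N$. Finally, Theorem~\ref{thm:rigid} uses the smoothness of $V$. A version for singular varieties might allow one to treat portraits that are not in general position, by restricting $f$ to an invariant subvariety.

\end{document}
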